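\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,mathtools,hyperref}
\usepackage[margin=1in]{geometry}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{prob}{Problem}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\TT}{\mathbb T}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cP}{\mathcal P}
\newcommand{\cT}{\mathcal T}
\newcommand{\sE}{\mathsf E}
\newcommand{\sF}{\mathsf F}
\newcommand{\sG}{\mathsf G}
\newcommand{\sK}{\mathsf K}
\newcommand{\sN}{\mathsf N}
\newcommand{\sT}{\mathsf T}
\newcommand{\sW}{\mathsf W}
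\newcommand{\sX}{\mathsf X}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\allowdisplaybreaks

\begin{document}
\title[The shallow water limit beyond shock formation]{On the shallow water limit of the free surface Euler equations beyond shock formation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine which bounded solutions of the Saint-Venant equations are strong long wave limits of the free surface Euler equations over a flat bottom, in horizontal dimension $d=1,2$. More precisely, we show that every bounded entropy solution, with arbitrary shocks and dry regions, is the limit for all times of H\"older continuous Euler flows that satisfy the local energy inequality. The anomalous dissipation of these flows converges to the dissipation measure of the entropy solution. The proof lifts the mollified Saint-Venant system to an exact relaxed flow in the fluid domain, and then removes the Reynolds stress and the unresolved energy flux by a convex integration scheme with pointwise control up to the free surface. Conversely, every bounded strong limit of flows satisfying the local energy inequality is an entropy solution, and it conserves energy if the flows have a H\"older exponent larger than $1/3$.
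\end{abstract}
\maketitle

\emph{Keywords}: Water waves; Saint-Venant equations; Entropy solutions; Local energy inequality

\emph{Mathematics Subject Classification}: 35Q31, 35L65, 76B15.

\section{Introduction}
Long gravity waves in shallow water steepen and break into bores. Tidal bores, dam-break floods and waves in the surf zone are commonly computed by treating the bore as a shock of the Saint-Venant equations \cite{Lan,Sto}. Energy is lost across such a shock, although the equations from which the model is derived contain no viscosity.

These are the free surface Euler equations. Let $d\in\{1,2\}$, $n=d+1$, and let $\eps$ be the ratio of depth to wavelength. In units of the wavelength and of the long wave speed, the fluid occupies
\[
\Omega=\{(t,x,z):\ t>0,\ x\in\R^d,\ 0<z<\eps H(t,x)\},
\]
and its velocity $u=(u^x,u^z)\in\R^d\times\R$ and pressure $P$ satisfy
\begin{equation}\label{E}
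\left\{\begin{aligned}
&\partial_tu+\Div(u\otimes u)+\nabla P=-\eps^{-1}e_z,\qquad \Div u=0 &&\text{in }\Omega,\\
&u^z=\eps(\partial_tH+u^x\cdot\nabla_xH),\qquad P=0&&\text{on }z=\eps H,\\
&u^z=0&&\text{on }z=0.
\end{aligned}\right.
\end{equation}
Here $\nabla$ and $\Div$ act in $(x,z)$. We denote depth integrals by
\[
[F](t,x)=\frac1\eps\int_0^{\eps H(t,x)}F(t,x,z)\dd z .
\]

\begin{defn}[Admissible weak solution]
Let $0<H\in C^1([0,\infty)\times\R^d)$ and $u,P\in C(\overline\Omega)$. We call $(H,u,P)$ an \emph{admissible weak solution} of \eqref{E} if the first line of \eqref{E} holds in $\mathcal D'(\Omega)$, the boundary conditions hold pointwise, and
\begin{equation}\label{LEI}
\mu:=-\partial_te-\Div\big((e+P)u\big)\ge0\quad\text{in }\mathcal D'(\Omega),\qquad e=\tfrac12|u|^2+\tfrac z\eps .
\end{equation}
\end{defn}

\subsection{The shallow water limit and bores}
As $\eps\to0$ one expects that $H\to h$ and $u\to(U,0)$, where $(h,U)(t,x)$ solves the Saint-Venant equations
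\begin{equation}\label{SV}
\partial_th+\Div_x(hU)=0,\qquad \partial_t(hU)+\Div_x(hU\otimes U)+\nabla_x\tfrac12h^2=0 .
\end{equation}

\begin{defn}[Entropy solution]
A pair $(h,U)\in L^\infty((0,\infty)\times\R^d)$ with $h\ge0$ is an \emph{entropy solution} if, in the sense of distributions, it satisfies \eqref{SV} and
\begin{equation}\label{ent}
D:=-\partial_t\big(\tfrac12h|U|^2+\tfrac12h^2\big)-\Div_x\big((\tfrac12h|U|^2+h^2)U\big)\ge0 .
\end{equation}
It has the initial datum $(h_0,U_0)\in L^\infty$ if $(h,hU)(t)\to(h_0,h_0U_0)$ in $L^1_{\rm loc}$ as $t\to0$ outside a null set of times.
\end{defn}

\begin{defn}[Shallow water limit]
A pair $(h,U)\in L^\infty$ is the \emph{shallow water limit} of a family, or a sequence, of admissible weak solutions $(H_\eps,u_\eps,P_\eps)$ if these are uniformly bounded and, as $\eps\to0$,
\begin{equation}\label{conv}
|H_\eps-h|+\big[|u_\eps-(U,0)|^2\big]\to0\quad\text{in }L^1_{\rm loc}([0,\infty)\times\R^d).
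\end{equation}
\end{defn}

As long as $(h,U)$ is smooth, the limit is well understood. It was justified for analytic data by Ovsjannikov \cite{Ovs} and Kano and Nishida \cite{KN}, for Sobolev data by Alvarez-Samaniego and Lannes \cite{AL} and Iguchi \cite{Igu}, and with vorticity by Castro and Lannes \cite{CL}. All these results stop before the first shock.

A shock between the depths $h_\pm$, crossed by the mass flux $j$, dissipates energy at the rate $|j|\,|h_+-h_-|^3/(4h_+h_-)$, as computed by Rayleigh \cite{Ray}. The loss is traditionally attributed to turbulence inside the bore. There are depth-averaged models of this turbulence, such as that of Richard and Gavrilyuk \cite{RG}, but the survey \cite{Lan} places the modeling of wave breaking beyond the reach of the existing justification theory. For a viscous fluid on an incline, Stevenson and Tice \cite{ST} recently constructed traveling bores through a shallow water limit.

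In an ideal fluid, the mechanism for a turbulent loss of energy is the anomalous dissipation predicted by Onsager \cite{Ons}, which is the measure $\mu$ in \eqref{LEI}; see Duchon and Robert \cite{DR}. This suggests the following formulation of the classical picture.

\begin{prob}[Shallow water limit with shocks]\label{prob}\leavevmode
\begin{enumerate}
\item[(a)] Is every shallow water limit an entropy solution?
\item[(b)] Is every entropy solution a shallow water limit, with $D$ the limit of the anomalous dissipation?
\end{enumerate}
\end{prob}

The difficult part is (b), which calls for weak solutions that dissipate energy. Without a free boundary, such solutions are provided by the convex integration method of De Lellis and Sz\'ekelyhidi \cite{DS09,DS13}, which led to the proof of Onsager's conjecture by Isett \cite{Ise18} and, in the plane, by Giri and Radu \cite{GR}. H\"older continuous flows on $\TT^3$ with the local energy inequality were obtained by Isett \cite{Ise22} and by De Lellis and Kwon \cite{DK}. Gebhard and Kolumb\'an \cite{GK} treated bounded flows in two dimensions. The method has also been applied to \eqref{SV} itself \cite{BMT,CDK}. Closest in spirit to (b) is the work of Chen, Vasseur, Wang and Yu \cite{CVWY}, who realized weak incompressible flows as low Mach number limits of weak compressible flows. We know of no earlier result that derives general entropy solutions of \eqref{SV} from \eqref{E}.

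\subsection{The main results}
The first theorem answers part (b). It requires no smallness, no bound on the total variation and no lower bound on the depth.

\begin{thm}\label{main}
There is an absolute constant $\beta>0$ with the following property. Let $d\in\{1,2\}$ and let $(h,U)$ be an entropy solution of \eqref{SV}. For all sufficiently small $\eps$ there is an admissible weak solution $(H_\eps,u_\eps,P_\eps)$ of \eqref{E}, with $H_\eps$ smooth and $u_\eps,P_\eps\in C^\beta(\overline{\Omega_\eps})$, such that $(h,U)$ is the shallow water limit of this family. Moreover, as $\eps\to0$:
\begin{enumerate}
\item[(i)] The dissipation $\mu_\eps$ is a smooth function and $[\mu_\eps]\to D$ in distributions. The pressure becomes hydrostatic, that is, $[|P_\eps-H_\eps+z/\eps|^2]\to0$ in $L^1_{\rm loc}$.
\item[(ii)] If $(h,U)$ has the initial datum $(h_0,U_0)$, then at $t=0$
\[
|H_\eps-h_0|+\big[|u_\eps-(U_0,0)|^2\big]\to0\quad\text{in }L^1_{\rm loc}(\R^d).
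\]
\item[(iii)] Let $\mathcal O\subset(0,\infty)\times\R^d$ be the largest open set on which $(h,U)$ is continuous and $h>0$. Then $H_\eps-h$ and $u_\eps-(U,0)$ tend to zero uniformly above every compact subset of $\mathcal O$.
\end{enumerate}
\end{thm}

The second theorem answers part (a). It also shows that the flows in Theorem \ref{main} have to be rough when there is a shock.

\begin{thm}\label{converse}
Every shallow water limit $(h,U)$ is an entropy solution of \eqref{SV}. If each $u_\eps$ belongs to $C^{\alpha}_{\rm loc}(\Omega_\eps)$ for some $\alpha=\alpha(\eps)>1/3$, then $D=0$.
\end{thm}

\begin{rem}
Thus the shallow water limits are exactly the entropy solutions. For $d=1$, global entropy solutions exist for all bounded data by Lions, Perthame and Souganidis \cite{LPS}. Theorem \ref{main} therefore covers the formation of bores from smooth waves, their interactions, and the dam-break problem over a wet or a dry bed.
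\end{rem}

\begin{rem}
The initial data of the Euler flows come out of the construction. They converge to the given datum by (ii), but we do not prescribe them. One cannot expect all admissible families with convergent data to have the same limit. Indeed, for $d=2$ there are Lipschitz data with infinitely many entropy solutions \cite{CDK}, and Theorem \ref{main} applies to each of these solutions.
\end{rem}

\begin{rem}
The exponent $\beta$ is small, and the H\"older norms depend on $\eps$. We do not address whether every $\beta<1/3$ is possible, or whether the flows are vanishing viscosity limits.
\end{rem}

\subsection{Main ideas}
Mollifying \eqref{SV} and \eqref{ent} produces a stress, an energy and an energy flux that the mollified fields do not account for. We interpret them as moments of a turbulent velocity. A Reynolds stress carries kinetic energy equal to half its trace. For the pressure law $h^2/2$, the available energy covers this cost precisely when $d\le2$. This is the condition $\gamma\le1+2/d$ that Chen, Vasseur and Yu \cite{CVY} used in gas dynamics.

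These depth-integrated quantities must then be distributed over the depth, so that the relaxed equations and the boundary conditions hold exactly. We give the stress a parabolic profile and the flux the square of that profile. Vertical redistribution of momentum and energy costs only $O(\eps)$, which a weak isotropic background turbulence dominates. An Airy stress function removes a non-hydrostatic mismatch at the bottom.

It remains to turn the relaxed flow into a solution. The relaxation with an unresolved energy flux, and the cancellation of that flux by cubic interactions, are due to Isett \cite{Ise22}; see also \cite{DK}. Our stress, however, vanishes on the boundary and is strongly anisotropic, and we need a pointwise bound on the perturbation that is uniform in $\eps$. We therefore give a self-contained scheme. As in Nash \cite{Nash}, each step removes one rank-one stress $f\otimes f$. The perturbation is $\theta f$, where $\theta$ is nearly transported by the flow and nearly constant along $f$. It thus behaves like a passive scalar, and overlapping waves produce no harmful interaction. As in \cite{GK}, the energy balance is part of a linear system, which we preserve exactly by localized plane waves in the manner of \cite{DS09}. All scales are powers of one weight that vanishes on the boundary.

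\vskip 2mm
\noindent\textbf{Organization}: Section \ref{sec2} contains the proof of Theorem \ref{main}, and Section \ref{sec3} that of Theorem \ref{converse}. Four elementary lemmas used in the iteration are proved in the appendix.

\section{Proof of Theorem \ref{main}}\label{sec2}
\subsection{The main propositions}
We first fix the parameters and state a quantitative form of the theorem.

\vskip 2mm
\noindent\textit{Parameters.} Let $M\ge1$ bound $h$ and $|U|$, and also $h_0$ and $|U_0|$ if there is an initial datum. Fix $0\le\varrho\in C_c^\infty((1,2)\times\R^d)$ with integral one. For $\ell\in(0,1)$ and $t\ge0$ put
\[
\av F(t,x)=\int F(t+\ell t',x+\ell x')\varrho(t',x')\dd t'\dd x' .
\]
For $\kappa\in(0,\frac18]$ we define
\begin{equation}\label{HV}
H=\av h+\kappa^2,\qquad V=\frac{\av{hU}}H,\qquad \sigma=\frac z{\eps H},\qquad s=6\sigma(1-\sigma).
\end{equation}
Then $|V|\le M$, $[s]=H$ and $[s^2]=\frac65H$. Matrices carry the operator norm, and tuples the sum of the norms of their entries.

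\begin{prop}\label{quant}
For all $\kappa$ and $\ell$ there is $\eps_0>0$ such that, for $\eps\le\eps_0$, the system \eqref{E} has an admissible weak solution $(H,u,P)$ with $H$ as in \eqref{HV}, $u,P\in C^\beta(\overline\Omega)$, $\mu=s\av D/H$ and $|u|+|P|\le C$. For all constants $0\le h_*\le M$ and $|U_*|\le M$, it satisfies on $\overline\Omega$
\begin{equation}\label{quant-est}
|H-h_*|+H|u-(U_*,0)|^2+H\big|P-H+\tfrac z\eps\big|^2\le C\Big(\kappa+\frac Y\kappa\Big),
\end{equation}
where $Y=\av{|h-h_*|+|hU-h_*U_*|}$. The constant $C$ depends only on $M$.
\end{prop}

\noindent\textbf{Proposition \ref{quant} implies Theorem \ref{main}.}
Let $Y_\ell(t,x)$ be the value of $Y$ at $(t,x)$ for the choice $(h_*,U_*)=(h,U)(t,x)$. Let $Y^0_\ell(x)$ be its value at $(0,x)$ for the choice $(h_0,U_0)(x)$, with $Y^0_\ell=0$ if there is no initial datum. As $\ell\to0$, both tend to zero in $L^1_{\rm loc}$, by the continuity of translations and the definition of the initial datum. Also $Y_\ell\to0$ locally uniformly in $\mathcal O$.

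Let $\mathcal O_j$ be a compact exhaustion of $\mathcal O$. For $j\ge8$ take $\kappa_j=1/j$ and $\ell_j\le1/j$ such that
\[
\|Y_{\ell_j}\|_{L^1(\{t+|x|\le j\})}+\|Y^0_{\ell_j}\|_{L^1(\{|x|\le j\})}+\|Y_{\ell_j}\|_{C(\mathcal O_j)}\le j^{-2}.
\]
Choose $\eps_j\le\eps_0(\kappa_j,\ell_j)$ strictly decreasing to zero, and use the parameters $(\kappa_j,\ell_j)$ when $\eps_{j+1}<\eps\le\eps_j$. Then \eqref{quant-est} gives \eqref{conv}, (ii), (iii) and the convergence of the pressure. Finally, $[\mu_\eps]=\av D\to D$ because $\ell_j\to0$. \qed

\vskip 2mm
To prove Proposition \ref{quant} we relax \eqref{E}. A \emph{state} is a field $Z=(v,p,R,\varphi)$, where $v,\varphi\in\R^n$, $p\in\R$ and $R$ is a symmetric $n\times n$ matrix. We set $\cC(Z)=(v,S,E,Q)$ with
\begin{equation}\label{cons}
S=v\otimes v+R+p\,\Id,\qquad E=\tfrac12|v|^2+\tfrac12\tr R,\qquad Q=(E+p)v+Rv+\varphi .
\end{equation}
Since $np=\tr S-2E$, the map $\cC$ is a polynomial bijection with polynomial inverse. The relaxed system is
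\begin{equation}\label{relax}
\Div v=0,\qquad\partial_tv+\Div S=0,\qquad\partial_tE+\Div Q=-\mu .
\end{equation}
For $R=0$, $\varphi=0$ and $p=P+z/\eps$, it reduces to the first line of \eqref{E} and the identity defining $\mu$ in \eqref{LEI}. We write $\widetilde Z\sim Z$ if $\cC(\widetilde Z)-\cC(Z)$ solves the linear system \eqref{relax} with $\mu=0$ in $\mathcal D'(\Omega)$. For $R>0$ we define the \emph{amplitude}
\[
\cA(Z)=\cA(R,\varphi)=\sqrt{\tr R}+\frac{|R^{-1/2}\varphi|}{\sqrt{\tr R}} .
\]

Inside the brackets $\av\cdot$ we write $U'=U-V$ and $h'=h-\av h$, where $V$ and $\av h$ are frozen at the point $(t,x)$. Put
\begin{equation}\label{NWX}
\sN=\av{hU'\otimes U'}+\kappa^2V\otimes V,\qquad\sW=\av{h'^2},\qquad\sX=\frac{\tr\sN+\sW}H .
\end{equation}
Note that $\sN\ge0$ and $\sX\le4M^2+M$.

\begin{prop}[Relaxed flow]\label{sub}
For all $\kappa$ and $\ell$ there is $\eps_0>0$ such that, for $\eps\le\eps_0$, there is a smooth, bounded and Lipschitz state $Z$ on $\overline\Omega$ with the following properties. It solves \eqref{relax} with $\mu=s\av D/H$, and $(H,v,\bar P)$, where $\bar P=p-z/\eps$, satisfies the boundary conditions in \eqref{E}. For some constant $K\ge1$,
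\begin{equation}\label{strict}
K^{-1}s\,\Id\le R\le Ks\,\Id,\qquad|\varphi|\le Ks^{3/2}.
\end{equation}
Finally, with $C$ depending only on $M$, we have in $\Omega$
\begin{equation}\label{sub-est}
|v-(V,0)|^2+\big|\bar P-H+\tfrac z\eps\big|^2+\cA(Z)^2\le C\Big(\kappa+\frac{\sX}{\sX+\kappa}\Big).
\end{equation}
\end{prop}

\begin{prop}[Convex integration]\label{hp}
There are absolute constants $\beta,C>0$ with the following property. Let $n\in\{2,3\}$, let $s:\R^{1+n}\to[0,\infty)$ be any bounded Lipschitz function, and let $\Omega=\{s>0\}$. Let $Z$ be a bounded Lipschitz state on $\Omega$ that satisfies \eqref{strict} for some $K\ge1$. Then there is a state $(u,\widetilde p,0,0)\sim Z$ such that
\[
|u-v|+|\widetilde p-p|\le C\cA(Z)\quad\text{in }\Omega,
\]
and $(u-v,\widetilde p-p)$, extended by zero, belongs to $C^\beta(\R^{1+n})$.
\end{prop}

It is essential that $C$ is independent of $K$ and of the Lipschitz constants.

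\vskip 2mm
\noindent\textbf{Propositions \ref{sub} and \ref{hp} imply Proposition \ref{quant}.}
Extend $H$, $s$ and $Z$ to $t<0$ by their values at $t=0$, and extend $s$ by zero outside the fluid. Proposition \ref{hp} applies, since it does not require $Z$ to solve any equation. Put $P=\widetilde p-z/\eps$. For $t>0$ the state $(u,\widetilde p,0,0)$ solves \eqref{relax} with $\mu=s\av D/H\ge0$. On the surface and on the bottom we have $(u,P)=(v,\bar P)$. Hence $(H,u,P)$ is an admissible weak solution of class $C^\beta$, and
\begin{equation}\label{uV}
|u-(V,0)|^2+\big|P-H+\tfrac z\eps\big|^2\le C\big(\kappa+\min\{1,\sX/\kappa\}\big).
\end{equation}
In particular $|u|+|P|\le C$. Next, $|H-h_*|\le Y+\kappa^2$ and $\sW\le\av{(h-h_*)^2}\le MY$. Since $h|U-U_*|^2\le2M|hU-h_*U_*|+2M^2|h-h_*|$, we also have
\[
\tr\sN+H|V-U_*|^2=\av{h|U-U_*|^2}+\kappa^2|U_*|^2\le C(Y+\kappa^2).
\]
Thus $H\sX+H|V-U_*|^2\le C(Y+\kappa^2)$, and \eqref{quant-est} follows from \eqref{uV}. \qed

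\subsection{Proof of Proposition \ref{sub}}
The proof has four steps: mollification, construction of the stress, construction of the energy flux, and estimates. In this subsection $C$ depends only on $M$.

\vskip 2mm
\noindent\textit{Step 1: Mollification.}
Let $\Pi=\frac12(\av{h^2}-H^2)$ and define
\begin{align*}
\sG&=\sN+\Pi\,\Id,&\sT&=\tfrac12H^2\Id+\sG,\\
\sK&=\tfrac12\tr\sN+\Pi+\kappa H,&\sE&=\tfrac12H|V|^2+\tfrac12H^2+\sK,
\end{align*}
and
\begin{equation}\label{F}
\sF=\tfrac12\av{h|U'|^2U'}-\tfrac12\kappa^2|V|^2V+\av{hh'U'}+\kappa^2\av hV .
\end{equation}
Expanding $U=V+U'$ and using $\av{hU'}=\kappa^2V$, we find
\[
\av{hU\otimes U}=HV\otimes V+\sN,\qquad \sF=\tfrac12\av{h|U|^2U'}-\sN V+\av{h^2U'}.
\]
Consequently,
\begin{align*}
HV\otimes V+\sT&=\av{hU\otimes U+\tfrac12h^2\Id},\\
\sE&=\av{\tfrac12h|U|^2+\tfrac12h^2}+\kappa H,\\
\sE V+\sT V+\sF&=\av{(\tfrac12h|U|^2+h^2)U}+\kappa HV .
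\end{align*}
Mollifying \eqref{SV} and \eqref{ent} therefore gives, for $t\ge0$,
\begin{equation}\label{mSV}
\left\{\begin{aligned}
&\partial_tH+\Div_x(HV)=0,\\
&H(\partial_tV+V\cdot\nabla_xV)+\Div_x\sT=0,\\
&\partial_t\sE+\Div_x(\sE V+\sT V+\sF)=-\av D .
\end{aligned}\right.
\end{equation}
All these fields are independent of $\eps$. They are bounded together with all their derivatives, and $H\ge\kappa^2$.

The leading parts of $R$ and $\varphi$ will be
\[
R_*=\frac1H\diag(\sG+\mathsf c\,\Id,\ \mathsf c),\qquad\varphi_*=\frac1H(\sF,0),\qquad\text{where }\ \mathsf c=\frac{2\sK-\tr\sG}n=\frac{(2-d)\Pi+2\kappa H}n .
\]
We claim that
\begin{equation}\label{star}
R_*\ge\frac1H\diag(\sN,0)+\frac\kappa4\Id,\qquad\sX+\kappa\le\tr R_*\le\sX+2\kappa,\qquad|R_*^{-1/2}\varphi_*|^2\le C(\sX+\kappa^3).
\end{equation}
Indeed, $\Pi=\frac12\sW-\kappa^2\av h-\frac12\kappa^4$, so $\frac12\sW-\frac18\kappa H\le\Pi\le\frac12\sW$. As $d\le2$, it follows that $\mathsf c\ge\frac12\kappa H$ and $\Pi+\mathsf c\ge\frac14\kappa H$. This is the first bound. The second follows from $\tr R_*=2\sK/H$. For the third, let $\xi=(\xi^x,\xi^z)\in\R^n$. The Cauchy--Schwarz inequality in \eqref{F}, with $|U'|\le2M$, gives
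\[
|\sF\cdot\xi^x|\le C\sqrt{\tr\sN+\sW}\,\sqrt{\xi^x\cdot\sN\xi^x}+M\kappa^2H|\xi| .
\]
By the first bound, $|\varphi_*\cdot\xi|\le C(\sqrt\sX+\kappa^{3/2})\sqrt{\xi\cdot R_*\xi}$. Taking $\xi=R_*^{-1}\varphi_*$ proves \eqref{star}.

\vskip 2mm
\noindent\textit{Step 2: Construction of the stress.}
Let $\cP_m$ be the class of polynomials in $\sigma$, of degree bounded independently of $\eps$, whose coefficients are functions of $(t,x)$ that are $O(\eps^m)$ together with all their derivatives. The implied constants may depend on $\kappa$, $\ell$ and $M$. We will use the following facts.
\begin{itemize}
\item We have $z\in\cP_1$ and $\cP_m\cP_{m'}\subset\cP_{m+m'}$.
\item The derivatives $\partial_t$ and $\nabla_x$, taken at fixed $z$, preserve $\cP_m$.
\item The derivative $\partial_z$ lowers the index by one, and integration in $z$ raises it by one.
\item An element of $\cP_m$ with zeros of order $i$ at $\sigma=0$ and $\sigma=1$ lies in $s^i\cP_m$.
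\end{itemize}

Set
\[
v=(V,-z\Div_xV),\qquad D_t=\partial_t+v\cdot\nabla .
\]
Then $\Div v=0$, and $D_t\sigma=0$ by \eqref{mSV}. So $v$ satisfies both kinematic boundary conditions. In terms of the total stress $\Sigma=R+\bar P\,\Id$, the momentum equation in \eqref{relax} reads
\begin{equation}\label{mom}
D_tv+\Div\Sigma=-\eps^{-1}e_z .
\end{equation}
A first symmetric solution $\Sigma_0$ is given by the blocks
\begin{align*}
\Sigma_0^{xx}&=H(1-\sigma)\Id+\frac sH\sG,\\
\Sigma_0^{xz}&=-\int_0^z\big(D_tV+\Div_x\Sigma_0^{xx}\big)\dd z'\ \in\ \cP_1,\\
\Sigma_0^{zz}&=\int_z^{\eps H}\big(\eps^{-1}+D_tv^z+\Div_x\Sigma_0^{xz}\big)\dd z'\ \in\ H(1-\sigma)+\cP_2 .
\end{align*}
We have $[\Sigma_0^{xx}]=\sT$, and $\Sigma_0^{xx}=0$ at $\sigma=1$. Hence at $\sigma=1$ we get $\Sigma_0^{xz}=-\eps(HD_tV+\Div_x\sT)=0$. Thus $\Sigma_0=0$ on the surface.

On the bottom, $\Sigma_0=\diag(H\,\Id,H+\varpi)$ for a function $\varpi(t,x)\in\cP_2$. To make the stress isotropic there, put
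\[
\Phi=\tfrac12\varpi z^2(1-\sigma)^3\in\cP_4,\qquad
\Sigma=\Sigma_0+\begin{pmatrix}\partial_z^2\Phi\,\Id&-\partial_z\nabla_x\Phi\\-\partial_z\nabla_x\Phi^{\mathsf T}&\Delta_x\Phi\end{pmatrix}.
\]
The added matrix is divergence free and lies in $\cP_2$. It vanishes at $\sigma=1$ and equals $\diag(\varpi\,\Id,0)$ at $\sigma=0$. Moreover $[\partial_z^2\Phi]=0$. So $\Sigma$ solves \eqref{mom}, and
\begin{equation}\label{Sigma}
\Sigma|_{\sigma=1}=0,\qquad\Sigma|_{\sigma=0}=(H+\varpi)\Id,\qquad[\Sigma^{xx}]=\sT .
\end{equation}

We split $\Sigma$ into pressure and Reynolds stress according to the available energy:
\[
k=s\Big(\frac\sK H-\frac{\eps^2}6H^2(\Div_xV)^2\Big),\qquad\bar P=\frac{\tr\Sigma-2k}n,\qquad R=\Sigma-\bar P\,\Id,\qquad p=\bar P+\frac z\eps .
\]
Then $\tr R=2k$. The energy density $\bar e=\frac12|v|^2+k+z/\eps$ satisfies $[\bar e]=\sE$. By \eqref{Sigma}, $\bar P=0$ on the surface and $R=0$ on both boundaries. Since $\Sigma\in H(1-\sigma)\Id+\frac sH\diag(\sG,0)+\cP_1$, we obtain
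\begin{equation}\label{PR}
\bar P\in H-\frac z\eps-\frac{s\,\mathsf c}H+\cP_1,\qquad R\in s(R_*+\cP_1).
\end{equation}

\vskip 2mm
\noindent\textit{Step 3: Construction of the energy flux.}
The last equation of \eqref{relax} reads $\partial_t\bar e+\Div(\bar ev+\Sigma v+\varphi)=-\mu$, with $\mu=s\av D/H$. It holds if we define
\[
\varphi^x=\frac{5s^2}{6H}\big(\sF-[v^z\Sigma^{xz}]\big),\qquad\varphi^z=-\int_0^z\Xi\dd z',
\]
where
\[
\Xi=\partial_t\bar e+\Div(\bar ev+\Sigma v)+\Div_x\varphi^x+\mu .
\]
By \eqref{mom} and $\Div v=0$,
\[
\Xi=D_tk+R:\nabla v+\Div_x\varphi^x+\mu .
\]
Since $D_ts=0$ and $\nabla v\in\cP_0$, this shows that $\Xi\in s\cP_0$.

Now integrate the first expression for $\Xi$ over the depth. The boundary terms vanish by the kinematic conditions and \eqref{Sigma}. Since $[(\Sigma v)^x+\varphi^x]=\sT V+\sF$, we obtain from \eqref{mSV}
\[
[\Xi]=\partial_t\sE+\Div_x(\sE V+\sT V+\sF)+\av D=0 .
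\]
Therefore $\varphi^z\in\cP_1$ has double zeros at $\sigma=0$ and $\sigma=1$, and
\begin{equation}\label{phi}
\varphi\in s^2\big(\tfrac56\varphi_*+\cP_1\big).
\end{equation}

\vskip 2mm
\noindent\textit{Step 4: Estimates.}
All components of $Z=(v,p,R,\varphi)$ lie in $\cP_0$, so $Z$ is smooth, bounded and Lipschitz on $\overline\Omega$. By \eqref{star}, \eqref{PR} and \eqref{phi}, there is $\eps_0(\kappa,\ell,M)>0$ such that for $\eps\le\eps_0$
\[
\tfrac12sR_*\le R\le2sR_*,\qquad\varphi\cdot R^{-1}\varphi\le\frac2s\,\varphi\cdot R_*^{-1}\varphi\le Cs^3(\sX+\kappa^3).
\]
Together with \eqref{phi} and $s\le\frac32$, this gives \eqref{strict} and
\[
\cA(Z)^2\le C(\sX+\kappa)+C\frac{\sX+\kappa^3}{\sX+\kappa}.
\]
Moreover $v-(V,0)\in\cP_1$ and $0\le\mathsf c/H\le\tr R_*$. After decreasing $\eps_0$, the other two terms in \eqref{sub-est} are therefore at most $C(\sX+\kappa)$. Since $\sX+\kappa\le C$, we have $\sX\le C\sX/(\sX+\kappa)$. This proves \eqref{sub-est} and Proposition \ref{sub}. \qed

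\subsection{Proof of Proposition \ref{hp}}
We write $y\in\R^{1+n}$ for the space-time variable and $\partial$ for the gradient in $y$. The states and coefficients in the iteration are locally Lipschitz in $\Omega$, and bounds on their gradients are understood almost everywhere.

A \emph{gauge} is a $1$-Lipschitz function $\eta:\R^{1+n}\to[0,\frac1{16}]$ with $\{\eta>0\}=\Omega$. If $\eta$ is a gauge, so is $\eta^a$ for every $a\ge1$.

\subsubsection{Iteration propositions}
\begin{prop}\label{stage}
There are absolute constants $b\ge4$ and $C_1$ such that, for every $K\ge1$, the following holds for some $\eta_*(K)>0$. Let $\eta\le\eta_*$ be a gauge. Let $Z$ be a state such that, for some function $\delta\ge\eta^{1/4}$,
\begin{equation}\label{ind}
|Z|\le K,\qquad|\partial Z|\le\eta^{-1},\qquad\delta\,\Id\le R\le K\delta\,\Id,\qquad|\varphi|\le K\delta^{3/2}.
\end{equation}
Then there is a state $\widetilde Z\sim Z$ with
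\begin{equation}\label{out}
|\widetilde v-v|\le C_1\cA(Z),\qquad|\widetilde p-p|+|\widetilde R-\eta^{1/2}\Id|+|\widetilde\varphi|\le\eta,\qquad|\partial\widetilde Z|\le\eta^{-b}.
\end{equation}
\end{prop}

\noindent\textbf{Proposition \ref{stage} implies Proposition \ref{hp}.}
By \eqref{strict}, $\sqrt{s/K}\le\cA(Z)\le C_K\sqrt s$. Put
\[
K'=K^3+3+\sup|Z|+C_1\sup\cA(Z),\qquad\eta_0=(\tau s)^4,\qquad\eta_q=\eta_0^{\,b^q},
\]
with a small constant $\tau>0$. If $\tau$ is small enough, then $\eta_0\le\eta_*(K')$ is a gauge, and $Z_0=Z$ satisfies \eqref{ind} with $(K',\eta_0)$ and $\delta=s/K$.

We define $Z_{q+1}$ by applying Proposition \ref{stage} to $Z_q$ with $(K',\eta_q)$. Let us check its hypotheses for $q\ge1$. Set $\delta_q=\frac12\eta_{q-1}^{1/2}\ge\eta_{q-1}\ge\eta_q^{1/4}$. By \eqref{out},
\[
|\partial Z_q|\le\eta_q^{-1},\qquad\delta_q\Id\le R_q\le3\delta_q\Id,\qquad|\varphi_q|\le3\delta_q^{3/2}.
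\]
Hence $\cA(Z_q)\le C\eta_{q-1}^{1/4}$. As long as the iteration is defined, we therefore have
\begin{equation}\label{incr}
|Z_{q+1}-Z_q|\le C\eta_{q-1}^{1/4}\quad(q\ge1),\qquad\sum_{q\ge1}\eta_{q-1}^{1/4}\le2\tau s,
\end{equation}
with $C$ absolute. Since $|Z_1|\le|Z|+C_1\cA(Z)+1$, the remaining hypothesis $|Z_q|\le K'$ follows by induction if $\tau$ is small.

The sequence converges uniformly to a state $(u,\widetilde p,0,0)\sim Z$. For small $\tau$,
\[
|u-v|+|\widetilde p-p|\le C_1\cA(Z)+C\tau s\le(C_1+1)\cA(Z).
\]

For the H\"older regularity, let $\beta=1/(16b^2)$ and extend $F_q=Z_{q+1}-Z_q$ by zero. From \eqref{incr} and $|F_0|\le C'\sqrt s$ we get, with $C'$ independent of $q$,
\[
|F_q|\le C'\eta_{q+1}^{4\beta}\ \text{ in }\R^{1+n},\qquad|\partial F_q|\le2\eta_{q+1}^{-1}\ \text{ in }\Omega .
\]
Take $y\in\Omega$ and $y'$ with $r:=\eta_{q+1}(y)\ge\eta_{q+1}(y')$. If $|y-y'|\ge r^2$, then
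\[
|F_q(y)-F_q(y')|\le2C'r^{4\beta}\le2C'r^{2\beta}|y-y'|^\beta .
\]
Otherwise $\eta_{q+1}\ge r/2$ on the segment from $y$ to $y'$, so
\[
|F_q(y)-F_q(y')|\le4r^{-1}|y-y'|\le4r^{1-2\beta}|y-y'|^\beta\le4r^{2\beta}|y-y'|^\beta .
\]
Since $\sum_q\sup\eta_{q+1}^{2\beta}<\infty$, the series $\sum_qF_q$ converges in $C^\beta(\R^{1+n})$. \qed

\vskip 2mm
Proposition \ref{stage} results from finitely many applications of the following step.

\begin{prop}\label{step}
There are absolute constants $b_0\ge2$ and $C_0$ such that, for every $K\ge1$, the following holds for some $\eta_*(K)>0$. Let $\eta\le\eta_*$ be a gauge, $Z$ a state, $f$ a vector field, and $\gamma,\rho$ scalar functions, with
\[
|(Z,f,\gamma,\rho)|\le K,\qquad|\partial(Z,f,\gamma,\rho)|\le\eta^{-1}.
\]
Then there are a scalar function $\theta$ and a state $\widetilde Z\sim Z$ such that
\[
|\theta|\le C_0(1+|\gamma|),\qquad|\widetilde Z-\cT(Z)|\le\eta,\qquad|\partial\theta|+|\partial\widetilde Z|\le\eta^{-b_0},
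\]
where
\begin{equation}\label{T}
\cT(Z)=\Big(v+\theta f,\ p,\ R-f\otimes f,\ \varphi-\tfrac12\gamma|f|^2f-\theta(R-f\otimes f-\rho\,\Id)f\Big).
\end{equation}
\end{prop}

In the rest of this section, the constants implicit in $\lesssim$ depend only on $K$.

\vskip 2mm
\noindent\textbf{Proposition \ref{step} implies Proposition \ref{stage}.}
Let $\rho=\eta^{1/2}\le\delta/2$ and $R'=R-\rho\,\Id$, so that $R/2\le R'\le R$. Lemma \ref{geom} gives
\[
R'=\sum_{k=1}^{n^2}f_k\otimes f_k,\qquad\varphi=\frac12\sum_{k=1}^{n^2}g_k|f_k|^2f_k,\qquad(1+|g_k|)|f_k|\le C\cA(Z),
\]
with $C$ absolute. Put $m_{ik}=f_i\cdot f_k/|f_k|^2$. The pair $(R'/\delta,\varphi/\delta^{3/2})$ stays in a compact subset of the domain of Lemma \ref{geom} that depends only on $K$. Also $\eta^{1/4}\le\delta\le K$. By homogeneity,
\[
|(f_k,g_k,m_{ik})|\lesssim1,\qquad|\partial(f_k,g_k,m_{ik})|\lesssim\delta^{-3/2}\eta^{-1}\le\eta^{-3/2}.
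\]

Starting from $Z^{(0)}=Z$, we define $(\theta_k,Z^{(k)})$ for $k=1,\dots,n^2$ by applying Proposition \ref{step} to $Z^{(k-1)}$, $f_k$ and $\rho$, with
\[
\gamma_k=g_k-2\sum_{i<k}m_{ik}\theta_i\qquad\text{and the gauge}\qquad\eta^{(k)}=\eta^{2(b_0+1)^{k-1}} .
\]
By induction, these data are bounded by a constant that depends only on $K$. Their gradients are $\lesssim\eta^{-3/2}$ for $k=1$, and $\lesssim(\eta^{(k-1)})^{-b_0}$ for $k>1$. So the gradients are at most $1/\eta^{(k)}$ if $\eta_*$ is small, and each application is legitimate.

Let $\cT_k$ be the map \eqref{T} formed with $(f_k,\gamma_k,\theta_k,\rho)$. Induction on $k$ shows that $\cT_k\circ\dots\circ\cT_1(Z)$ equals
\[
\Big(v+\sum_{i\le k}\theta_if_i,\ \ p,\ \ \rho\,\Id+\sum_{l>k}f_l\otimes f_l,\ \ \frac12\sum_{l>k}\Big(g_l-2\sum_{i\le k}m_{il}\theta_i\Big)|f_l|^2f_l\Big).
\]
The maps $\cT_k$ are affine with coefficients $\lesssim1$, and $\eta^{(k)}\le\eta^2$. Hence $\widetilde Z=Z^{(n^2)}$ satisfies
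\[
\Big|\widetilde Z-\Big(v+\sum_k\theta_kf_k,\ p,\ \rho\,\Id,\ 0\Big)\Big|\lesssim\eta^2 ,
\]
and this error is at most $\eta$ if $\eta_*$ is small. Finally, $|m_{ik}||f_k|\le|f_i|$ gives
\[
|\theta_kf_k|\le C_0(1+|g_k|)|f_k|+2C_0\sum_{i<k}|\theta_if_i| .
\]
Thus $\sum_k|\theta_kf_k|\le C\cA(Z)$ with $C$ absolute. Since $\eta\le\sqrt\delta\le\cA(Z)$, we obtain \eqref{out} with $b=2(b_0+1)^9$. \qed

\subsubsection{Proof of Proposition \ref{step}}
We compute the desired increment of $\cC(Z)$, construct $\theta$, and then realize the increment by solutions of the linear system.

\vskip 2mm
\noindent\textit{Step 1: The increment.}
Identify an increment $(w,S',E',Q')$ of $\cC(Z)$ with the pair
\[
\mathbf S=\begin{pmatrix}0&w^{\mathsf T}\\w&S'\end{pmatrix},\qquad\mathbf Q=(E',Q').
\]
It solves \eqref{relax} with $\mu=0$ if and only if $\mathbf S$ and $\mathbf Q$ are divergence free in $y$.

For any function $\theta$, formulas \eqref{cons} and \eqref{T} show that $\cC(\cT(Z))-\cC(Z)$ has the components
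\begin{align*}
&w=\theta f,\qquad S'=\theta(v\otimes f+f\otimes v)+(\theta^2-1)f\otimes f,\qquad E'=\theta\,v\cdot f+\tfrac12(\theta^2-1)|f|^2,\\
&Q'=E'v+\big((E+E'+p+\rho)\theta-v\cdot f-\tfrac12\gamma|f|^2\big)f .
\end{align*}
Let $\mathbf v=(1,v)$ and $\mathbf f=(0,f)$. For $G\in\R^3$ define $\mathcal L(y)G=(\mathbf A,\mathbf B)$ by
\begin{equation}\label{L}
\begin{aligned}
\mathbf A&=G^1(\mathbf v\otimes\mathbf f+\mathbf f\otimes\mathbf v)+G^2\,\mathbf f\otimes\mathbf f,\\
\mathbf B&=\big(G^1v\cdot f+\tfrac12G^2|f|^2\big)\mathbf v+\big(G^1(E+p+\rho-\tfrac12|f|^2)+G^2v\cdot f+\tfrac12G^3|f|^2\big)\mathbf f ,
\end{aligned}
\end{equation}
where the superscripts denote components. The map $\mathcal L(y)$ is linear, and the formulas above become
\begin{equation}\label{key}
\cC(\cT(Z))-\cC(Z)=\mathcal L\,(\theta,\ \theta^2-1,\ \theta^3-\gamma).
\end{equation}
Only the directions $\mathbf v$ and $\mathbf f$ occur in \eqref{L}. This is the purpose of the last term in \eqref{T}.

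\vskip 2mm
\noindent\textit{Step 2: Construction of the perturbation.}
Take the points $y_j$, balls $B_j$, colors $c(j)\in\{1,\dots,J\}$ and cutoffs $\chi_j$ of Lemma \ref{cover}. Write $\eta_j=\eta(y_j)$. Since $n\ge2$, we can choose a unit vector $\xi_j\perp f(y_j)$. Set
\[
\zeta_j=(-\xi_j\cdot v(y_j),\ \xi_j),\qquad\lambda_j=\eta_j^{-3-2c(j)} .
\]
The vector $\zeta_j$ is orthogonal to $\mathbf v$ and $\mathbf f$ at $y_j$, and $B_j$ has radius $3\eta_j^3$. Therefore
\begin{equation}\label{orth}
|\zeta_j\cdot\mathbf v|+|\zeta_j\cdot\mathbf f|\lesssim\eta_j^2\quad\text{on }B_j .
\end{equation}

At each point at most $J$ cutoffs are nonzero, so $\sum_j\chi_j^3\ge J^{-1/2}$ by H\"older's inequality. Let $\hat\gamma=\gamma/\sum_j\chi_j^3$. With the profile $\psi$ of Lemma \ref{profile}, define for $0\le c\le J$
\[
\Theta_c=\sum_{c(j)\le c}\chi_j\,\psi(\hat\gamma,\lambda_j\zeta_j\cdot y),\qquad a_c=\sum_{c(j)\le c}\chi_j^2,\qquad\theta=\Theta_J .
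\]
Then $|\Theta_c|\le C_0(1+|\gamma|)$ with $C_0$ absolute. Moreover,
\begin{equation}\label{grad}
|\partial\chi_j|+|\partial\hat\gamma|+|\partial a_c|\lesssim\eta^{-3},\qquad|\partial\Theta_c|\lesssim\eta^{-3-2c}.
\end{equation}

We decompose the argument of $\mathcal L$ in \eqref{key} color by color. The vectors
\[
N_c=\Big(\Theta_c,\ \ \Theta_c^2-a_c,\ \ \Theta_c^3+3(1-a_c)\Theta_c-\hat\gamma\sum_{c(j)\le c}\chi_j^3\Big)
\]
satisfy $N_0=0$ and $N_J=(\theta,\theta^2-1,\theta^3-\gamma)$. Balls of the same color are disjoint. Expanding $N_c-N_{c-1}$ on each of them and summing over $c$ gives
\begin{equation}\label{tele}
(\theta,\ \theta^2-1,\ \theta^3-\gamma)=\sum_jG_j(y,\lambda_j\zeta_j\cdot y).
\end{equation}
Here, with $c=c(j)$ and $\psi=\psi(\hat\gamma(y),\omega)$, the components of $G_j(y,\omega)$ are
\begin{align*}
G_j^1&=\chi_j\psi,\\
G_j^2&=2\Theta_{c-1}\chi_j\psi+\chi_j^2(\psi^2-1),\\
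G_j^3&=3(\Theta_{c-1}^2+1-a_c)\chi_j\psi+3\Theta_{c-1}\chi_j^2(\psi^2-1)+\chi_j^3(\psi^3-\hat\gamma).
\end{align*}
By Lemma \ref{profile}, each $G_j$ has mean zero in $\omega\in\TT$.

\vskip 2mm
\noindent\textit{Step 3: The new state.}
Let $W_j(y,\omega)=\mathcal L(y)G_j(y,\omega)=(\mathbf A_j,\mathbf B_j)$. It has mean zero in $\omega$, it vanishes where $\chi_j=0$, and $(\mathbf A_j)_{00}=0$. By \eqref{L}, \eqref{orth} and \eqref{grad},
\[
|W_j|+|\partial_\omega W_j|\lesssim1,\qquad|\partial_yW_j|\lesssim\eta_j^{-1-2c(j)}=\eta_j^2\lambda_j,\qquad|\mathbf A_j\zeta_j|+|\mathbf B_j\cdot\zeta_j|\lesssim\eta_j^2 .
\]
Lemma \ref{wave} with $\alpha=\eta_j^2$ yields a divergence free pair $I_j=(\mathbf S_j,\mathbf Q_j)$ such that
\[
|I_j(y)-W_j(y,\lambda_j\zeta_j\cdot y)|\lesssim\eta_j^2,\qquad|\partial I_j|\lesssim\lambda_j .
\]
It is supported in $B_j$, because $\lambda_j^{-1}<\eta_j^3$. Define
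\[
\widetilde Z=\cC^{-1}\Big(\cC(Z)+\sum_jI_j\Big).
\]
The sum is locally finite in $\Omega$, so $\widetilde Z\sim Z$. By \eqref{key} and \eqref{tele}, $|\cC(\widetilde Z)-\cC(\cT(Z))|\lesssim\eta^2$. The maps $\cC$ and $\cC^{-1}$ are Lipschitz on bounded sets, hence
\[
|\widetilde Z-\cT(Z)|\lesssim\eta^2,\qquad|\partial\theta|+|\partial\widetilde Z|\lesssim\eta^{-3-2J}.
\]
Taking $b_0=2J+4$ and $\eta_*$ small proves Proposition \ref{step}. The proof of Theorem \ref{main} is complete. \qed

\section{Proof of Theorem \ref{converse}}\label{sec3}
We first integrate the equations over the depth and then pass to the limit.

\vskip 2mm
\noindent\textit{Step 1: Depth integration.}
Let $(H,u,P)$ be an admissible weak solution and $\sigma=z/(\eps H)$. Suppose that $F_0,F,G\in C(\overline\Omega)$ satisfy $\partial_tF_0+\Div F\le G$ in $\mathcal D'(\Omega)$ and
\begin{equation}\label{tang}
F_0\,\partial_t\sigma+F\cdot\nabla\sigma=0\quad\text{at }\sigma=0\text{ and }\sigma=1 .
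\end{equation}
Then $\partial_t[F_0]+\Div_x[F^x]\le[G]$, and the same holds with equalities. To see this, test with $\phi(t,x)\chi_r(\sigma)$. Here $\phi\ge0$, and $\chi_r\in C_c^\infty((0,1);[0,1])$ equals one on $[r,1-r]$ and satisfies $|\chi_r'|\le2/r$. The term containing $\chi_r'$ tends to zero with $r$, by \eqref{tang} and continuity.

The kinematic conditions say that $(1,u)$ satisfies \eqref{tang}. Moreover, $P=0$ at $\sigma=1$, while $\nabla_x\sigma=0$ and $u^z=0$ at $\sigma=0$. Hence \eqref{tang} holds for the balance laws of mass, horizontal momentum and energy. We obtain
\begin{equation}\label{depth}
\begin{gathered}
\partial_tH+\Div_x[u^x]=0,\qquad\partial_t[u^x]+\Div_x[u^x\otimes u^x]+\nabla_x[P]=0,\\
\partial_t[e]+\Div_x[(e+P)u^x]\le0,
\end{gathered}
\end{equation}
with equality in the last relation if $\mu=0$. Multiplying the vertical momentum equation by $z$ gives
\[
\partial_t(zu^z)+\Div(zu^zu+zPe_z)=(u^z)^2+P-z/\eps ,
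\]
and \eqref{tang} holds again. Thus
\begin{equation}\label{hydro}
[P]=\tfrac12H^2-[(u^z)^2]+\partial_t[zu^z]+\Div_x[zu^zu^x].
\end{equation}

\vskip 2mm
\noindent\textit{Step 2: Passage to the limit.}
By \eqref{conv} and the uniform bounds, for every polynomial $F$ we have in $L^1_{\rm loc}$
\[
[F(u_\eps)]\to hF(U,0),\qquad\big[\tfrac z\eps F(u_\eps)\big]\to\tfrac12h^2F(U,0).
\]
Since $z=O(\eps)$, identity \eqref{hydro} gives $[P_\eps]\to\frac12h^2$ in distributions. As $[P_\eps]$ is bounded, the convergence holds weakly-$*$ in $L^\infty$. Hence
\[
[P_\eps u_\eps^x]=[P_\eps]U+[P_\eps(u_\eps^x-U)]\to\tfrac12h^2U
\]
in distributions. Letting $\eps\to0$ in \eqref{depth} gives \eqref{SV} and \eqref{ent}. If $\mu_\eps=0$ for all $\eps$, it also gives $D=0$.

\vskip 2mm
\noindent\textit{Step 3: Regular flows.}
If $u\in C^\alpha_{\rm loc}(\Omega)$ with $\alpha>1/3$, then $\mu=0$ by the argument of Constantin, E and Titi \cite{CET}, which we recall. Let $p=P+z/\eps$, denote space-time mollification at scale $r$ by a subscript, and put $R_r=(u\otimes u)_r-u_r\otimes u_r$. On compact subsets of $\Omega$,
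\[
\partial_t\tfrac12|u_r|^2+\Div\big((\tfrac12|u_r|^2+p_r)u_r+R_ru_r\big)=R_r:\nabla u_r ,
\]
with $R_r=O(r^{2\alpha})$ and $\nabla u_r=O(r^{\alpha-1})$. Letting $r\to0$ gives $\mu=0$. This proves Theorem \ref{converse}. \qed

\appendix
\section{}
Throughout the appendix, $n\in\{2,3\}$ and $\TT=\R/\mathbb Z$.

\begin{lem}[Geometric lemma]\label{geom}
On the set of pairs $(R,\varphi)$ with $R>0$ there are smooth functions $f_k(R)\in\R^n\setminus\{0\}$ and $g_k(R,\varphi)\in\R$, $1\le k\le n^2$, such that
\[
R=\sum_kf_k\otimes f_k,\qquad\varphi=\frac12\sum_kg_k|f_k|^2f_k,\qquad(1+|g_k|)|f_k|\le C\cA(R,\varphi),
\]
with $C$ absolute. For $r>0$ they satisfy $f_k(r^2R)=rf_k(R)$ and $g_k(r^2R,r^3\varphi)=g_k(R,\varphi)$.
\end{lem}
\begin{proof}
Let $\nu_k$ be the $n^2$ vectors $e_i$ and $e_i\pm e_j$, $i<j$, each divided by $\sqrt{2n-1}$. Then $\sum_k\nu_k\otimes\nu_k=\Id$. No nonzero quadratic form vanishes at all the $\nu_k$. By compactness, there is $c>0$ such that $\sum_k(\xi\cdot\nu_k)^2(\xi'\cdot\nu_k)^2\ge c$ for all unit vectors $\xi,\xi'$.

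Put $f_k=R^{1/2}\nu_k$ and $\Gamma=\sum_k|f_k|^2\nu_k\otimes\nu_k$. If $\xi'$ is a unit eigenvector for the largest eigenvalue of $R$, then $|f_k|^2\ge|R|(\xi'\cdot\nu_k)^2$. Hence $\Gamma\ge c|R|\,\Id$. Define
\[
g_k=2\,\nu_k\cdot\Gamma^{-1}R^{-1/2}\varphi .
\]
Both identities and the homogeneity follow by substitution. The estimate follows from $|f_k|\le|R|^{1/2}$ and $|g_k|\le2|R^{-1/2}\varphi|/(c|R|)$.
\end{proof}

\begin{lem}[Whitney covering]\label{cover}
There are absolute constants $J$ and $C$ with the following property. For every gauge $\eta$ there are countably many points $y_j\in\Omega$ and colors $c(j)\in\{1,\dots,J\}$ such that, with $r_j=\eta(y_j)^3$:
\begin{enumerate}
\item[(i)] The balls $B_j=B(y_j,3r_j)\Subset\Omega$ form a locally finite family in $\Omega$. Balls of the same color are disjoint, and $\frac12\le\eta/\eta(y_j)\le2$ on $B_j$.
\item[(ii)] There are $0\le\chi_j\in C_c^\infty(B(y_j,2r_j))$ with $\sum_j\chi_j^2=1$ in $\Omega$ and $|\partial\chi_j|\le C/r_j$.
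\end{enumerate}
\end{lem}
\begin{proof}
Let $r=\eta^3$. For $y\in\Omega$ we have $|\eta-\eta(y)|\le\eta(y)/80$ on the closure of $B(y,3r(y))$. So these balls are compactly contained in $\Omega$, and the radii of two of them that meet differ by a factor of at most $2$.

Choose a maximal family of points for which the balls $B(y_j,r_j/10)$ are disjoint. By maximality, the balls $B(y_j,r_j)$ cover $\Omega$. By comparing volumes, each $B_j$ meets fewer than $J$ others, with $J$ absolute. A greedy coloring gives (i). For (ii), take standard cutoffs $\widetilde\chi_j\in C_c^\infty(B(y_j,2r_j))$ equal to one on $B(y_j,r_j)$, and set $\chi_j=\widetilde\chi_j(\sum_k\widetilde\chi_k^2)^{-1/2}$.
\end{proof}

\begin{lem}[Profiles with prescribed third moment]\label{profile}
There is a smooth function $\psi:\R\times\TT\to\R$ such that $|\psi(\gamma,\omega)|\le C(1+|\gamma|)$ and
\[
\int_\TT\psi(\gamma,\omega)\dd\omega=0,\qquad\int_\TT\psi(\gamma,\omega)^2\dd\omega=1,\qquad\int_\TT\psi(\gamma,\omega)^3\dd\omega=\gamma .
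\]
\end{lem}
\begin{proof}
Fix $\phi\in C_c^\infty(0,1)$ with $\int\phi=0$, $\int\phi^2=1$ and $c:=\int\phi^3>0$. For $m\ge2$, the function $\phi_m(\omega)=m\phi(m^2\omega)$ is supported in $(0,\frac14)$. The integrals of its first three powers are $0$, $1$ and $cm$. For $\omega\in[0,1]$ take
\[
\psi(\gamma,\omega)=\frac{\phi_{m_+}(\omega)-\phi_{m_-}(\omega-\frac12)}{\sqrt2},\qquad m_\pm=2+\frac{\sqrt2}c\big(\sqrt{1+\gamma^2}\pm\gamma\big).
\]
The two terms have disjoint supports, and $2^{-3/2}c(m_+-m_-)=\gamma$.
\end{proof}

The last lemma is a variant of the localized plane waves of \cite{DS09}.

\begin{lem}[Localized waves]\label{wave}
Let $K,\lambda\ge1$ and $0<\alpha\le1$. Let $\zeta=(\zeta_0,\xi)$ with $|\xi|=1$ and $|\zeta_0|\le K$. Let $W=(\mathbf A,\mathbf B)$ be a Lipschitz function of $(y,\omega)\in\R^{1+n}\times\TT$ with mean zero in $\omega$. Here $\mathbf A$ is a symmetric matrix of size $1+n$ with $\mathbf A_{00}=0$, and $\mathbf B\in\R^{1+n}$. Suppose that
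\[
|W|+|\partial_\omega W|\le K,\qquad|\partial_yW|\le K\alpha\lambda,\qquad|\mathbf A\zeta|+|\mathbf B\cdot\zeta|\le K\alpha .
\]
Then there is a Lipschitz pair $I=(\mathbf S,\mathbf Q)$ on $\R^{1+n}$, with $\mathbf S$ symmetric and $\mathbf S_{00}=0$, such that $\mathbf S$ and $\mathbf Q$ are divergence free and
\[
|I(y)-W(y,\lambda\zeta\cdot y)|\le C_K\alpha,\qquad|\partial I|\le C_K\lambda .
\]
Its support lies within distance $\lambda^{-1}$ of the support of $W$ in $y$.
\end{lem}
\begin{proof}
Mollify $W$ in $y$ at scale $\lambda^{-1}$. This changes $W$ by $O(\alpha)$ and preserves the hypotheses. It also gives $|\partial_y^kW|\le C_K\alpha\lambda^k$ for $k=1,2,3$. The mean zero primitives $\partial_\omega^{-1}W$ and $\partial_\omega^{-2}W$ obey the same bounds.

Let $\mathbf a=(0,\xi)$, and consider the first order operators
\[
T_{ik}(\partial)=\delta_{ik}\,\mathbf a\cdot\partial-\mathbf a_i\partial_k,\qquad0\le i,k\le n .
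\]
They satisfy $\sum_i\partial_iT_{ik}(\partial)=0$ and $T_{0k}(\partial)=\delta_{0k}\,\mathbf a\cdot\partial$. Define
\begin{align*}
\mathbf S_{ij}&=\lambda^{-2}\sum_{k,l}T_{ik}(\partial)T_{jl}(\partial)\Big((\partial_\omega^{-2}\mathbf A_{kl})(y,\lambda\zeta\cdot y)\Big),\\
\mathbf Q_i&=\lambda^{-1}\sum_kT_{ik}(\partial)\Big((\partial_\omega^{-1}\mathbf B_k)(y,\lambda\zeta\cdot y)\Big).
\end{align*}
Both fields are divergence free and have the stated support. The matrix $\mathbf S$ is symmetric, and $\mathbf S_{00}=0$.

The terms in which every derivative falls on the phase are $T(\zeta)\mathbf AT(\zeta)^{\mathsf T}$ and $T(\zeta)\mathbf B$. Since $T(\zeta)=\Id-\mathbf a\otimes\zeta$, they differ from $\mathbf A$ and $\mathbf B$ by $O(\alpha)$. Every other term contains a derivative of the amplitude in $y$, and is $O(\alpha)$. Differentiating once more and using the same bounds gives $|\partial I|\le C_K\lambda$.
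\end{proof}

\end{document}
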